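\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\begin{document}

\title{The speed of divergent Teichm\"uller geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In every Teichm\"uller disk, the rays that escape to infinity in moduli space with speed at least $v$, where $0<v<1/3$, form a set of Hausdorff dimension at most $\frac12(1-v-\sqrt{v+v^2})^2$. Equality holds for almost every surface in every orbit closure of rank at least two. We also find the packing dimension. In the stratum $\HH(1,1)$ the uniquely ergodic directions already have the full dimension. In $\HH(2)$, on the other hand, sufficiently fast divergence forces nonergodicity.
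\end{abstract}

\section{Introduction and Statement of theorems}

Let $\M_g$ be the \emph{moduli space} of closed Riemann surfaces of genus $g\geq2$, with the Teichm\"uller distance $d$. A holomorphic quadratic differential $q$ on a surface $X_0$ gives a flat metric with cone points. Each direction $\theta$ in this metric determines a foliation $F_\theta$ by straight lines. It also determines a unit speed \emph{Teichm\"uller ray} $X_{\theta,t}$, along which the leaves of $F_\theta$ are contracted by $e^{-t}$. These rays fill the \emph{Teichm\"uller disk} of $q$. A direction is \emph{divergent} if $d(X_0,X_{\theta,t})\to\infty$.

Masur \cite{Ma} proved that $\theta$ is divergent whenever $F_\theta$ is minimal and not uniquely ergodic. Cheung and Masur \cite{CM} disproved the converse, with an Abelian differential in the stratum $\HH(2)$. Their example raises two questions. How many rays diverge at a given rate? And does the rate say anything about $F_\theta$?

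Much is known about slow rates. Sufficiently slow divergence implies unique ergodicity \cite{CE,Tr}. The divergent directions always have Hausdorff dimension at most $1/2$ \cite{Ma,Al}, and those that diverge on average have dimension exactly $1/2$ \cite{AM}. After \cite{MS,Che,AC,ChM}, Gottlieb Fenves \cite{GF} has shown that the nonergodic directions, and hence the divergent ones, have dimension $1/2$ for almost every surface in each stratum of Abelian differentials. The depth of isolated excursions to infinity is studied in \cite{MTW}.

We consider the fastest possible order of divergence, which is linear. Define the \emph{speed} of $\theta$ by
$$\sigma(\theta)=\liminf_{t\to\infty}\frac{d(X_0,X_{\theta,t})}{t}\in[0,1],$$
and let $D(v)=\{\theta:\sigma(\theta)\geq v\}$. For $0<v<1/3$ put
$$f_H(v)=\frac12\Big(1-v-\sqrt{v+v^2}\Big)^2,\qquad f_P(v)=\frac{1-3v}{2(1-v)},$$
and for $v\geq1/3$ put $f_H(v)=f_P(v)=0$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension.

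\begin{theorem}\label{th:upper}
For every holomorphic quadratic differential and every $v>0$,
$$\dim_H D(v)\leq f_H(v),\qquad \dim_P D(v)\leq f_P(v).$$
\end{theorem}

Thus $1/3$ is a critical speed, the same in every genus. The next theorem shows that the bounds are sharp. By an \emph{orbit closure} we mean a $GL^+(2,\R)$ orbit closure $\N$ of translation surfaces. It is a linear manifold in period coordinates and carries an ergodic Lebesgue measure \cite{EM,EMM}. Its \emph{rank} is half the dimension of the image of its tangent space in absolute cohomology.

\begin{theorem}\label{th:equal}
If $\N$ has rank at least two, then for almost every surface in $\N$ and every $v>0$,
$$\dim_H D(v)=f_H(v),\qquad \dim_P D(v)=f_P(v).$$
If $\N$ has rank one, then on every surface in $\N$ only the directions of cylinders have positive speed.
\end{theorem}

The first assertion applies to every component of every stratum of Abelian differentials with $g\geq2$. By passing to double covers it applies to every stratum of holomorphic quadratic differentials except $\mathcal Q(2,2)$, and so to almost every Teichm\"uller disk in $\M_g$. Letting $v\to0$ shows that, on these surfaces, the linearly divergent directions alone have dimension $1/2$.

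Our last theorem concerns the foliations. The two strata of genus two behave in opposite ways.

\begin{theorem}\label{th:two}
\begin{enumerate}
\item[(a)] For almost every surface in $\HH(1,1)$ and every $v>0$, the uniquely ergodic directions in $D(v)$ have Hausdorff dimension $f_H(v)$ and packing dimension $f_P(v)$.
\item[(b)] For almost every surface in $\HH(2)$, the same holds for the minimal nonergodic directions in $D(v)$.
\item[(c)] On every surface in $\HH(2)$, every direction of speed greater than $3-2\sqrt2$ is nonergodic with respect to area.
\end{enumerate}
\end{theorem}

Part (a) shows that the phenomenon of \cite{CM} occurs at linear speed, on sets as large as Theorem~\ref{th:upper} allows. Part (c) is a converse to Masur's theorem, in the stratum where the unrestricted converse was disproved. Note that $3-2\sqrt2<1/3$. We do not claim that this constant is optimal, and we have not proved the analogue of (a) in higher genus.

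The speed is an analogue of the uniform exponent in Diophantine approximation; see \cite{BCC,DFSU} for dimension results in that setting. The optimization in Section~3 is of the kind used by Bugeaud and Liao \cite{BL}.

We first show that the speed is governed by flat cylinders of large modulus. While such a cylinder is growing, the direction must stay close to that of the cylinder. This gives Theorem~\ref{th:upper}. For the lower bounds we build a tree of cylinders, using a theorem of Vorobets in place of Dirichlet's theorem, as in \cite{Cha,MTW}. A branch can die if the whole surface is used up by cylinders of large modulus. As in \cite{GF}, one must therefore estimate a probability conditioned on a very unlikely past. We do this by stretching the previous cylinder of the branch. The stretch hardly changes the past but randomizes the future, and it is available in every orbit closure by a theorem of Wright. No mixing estimates are needed.

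\section{Cylinders and distance in moduli space}

A \emph{cylinder} $C$ is a maximal open annulus of parallel closed geodesics. We write $|C|$ for its area. Its modulus $\Mod_C$ is its width divided by its circumference. If two distinct cylinders meet then they cross, and the circumference of each is at least the width of the other. Hence
\begin{equation}\label{eq:cross}
\Mod_C\Mod_{C'}\leq1\quad\text{if $C\neq C'$ and $C\cap C'\neq\emptyset$.}
\end{equation}
In particular, at most $N=3g-3$ cylinders have modulus greater than $1$.

Vorobets \cite[Theorem 1.3]{Vo} proved that there is $c=c(g)\in(0,1)$ such that every translation surface of area $S$ has a cylinder of area at least $cS$ and circumference at most $\sqrt S/c$. This cylinder has modulus at least $c^3$ and width at least $c^2\sqrt S$.

The orientation double cover of a holomorphic quadratic differential has the same set of moduli of cylinders as the differential itself. So the next proposition reduces everything to translation surfaces.

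\begin{proposition}\label{prop:dist}
If $M(t)$ is the largest modulus of a cylinder on $X_{\theta,t}$, then
$\sigma(\theta)=\liminf_{t\to\infty}\frac1{2t}\log M(t)$.
\end{proposition}

\begin{proof}
Let $\Ext(Y)$ be the least extremal length of an essential simple closed curve on $Y$. Minsky's product regions theorem \cite{Mi2} gives
$$d(X_0,Y)=\tfrac12\log(1/\Ext(Y))+O(1).$$
The reciprocal of the extremal length of a short curve is comparable to the sum of the moduli of its flat cylinder and its two expanding annuli. On a surface of unit area the latter moduli are $O(\log(2+1/\ell))$, where $\ell$ is the flat length of the curve \cite[\S4]{Mi1}, \cite[\S5]{CRS}. Along the ray $1/\ell=O(e^t)$. Therefore
$$c^3\leq M(t)\leq 1/\Ext(X_{\theta,t})=O(M(t)+t),$$
and $d(X_0,X_{\theta,t})=\frac12\log M(t)+O(\log t)$.
\end{proof}

From now on $X$ is a translation surface, and we index directions by their \emph{slope} $s=x/y$. Let $h_s(x,y)=(x-sy,y)$ and $g_t(x,y)=(e^tx,e^{-t}y)$. The path $g_th_sX$ stays a bounded distance from the ray in direction $s$. For a nonhorizontal cylinder $C$ with holonomy $(x_C,y_C)$, $y_C>0$, set
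$$s(C)=x_C/y_C,\qquad a(C)=\log\big(y_C/\sqrt{|C|}\big).$$
Its modulus on $g_th_sX$ is given by
\begin{equation}\label{eq:mod}
1/\Mod_C(s,t)=e^{2a(C)}\big(e^{-2t}+e^{2t}(s-s(C))^2\big).
\end{equation}
So if $|s-s(C)|=e^{-2m}$, then $\frac12\log\Mod_C(s,t)$ is concave in $t$ and lies between $\min(t-a(C),\,2m-a(C)-t)$ and this number minus $\frac12\log2$. The modulus of a horizontal cylinder is a constant times $e^{-2t}$.

\begin{lemma}\label{lem:count}
Let $I$ be an interval. The following hold with constants depending only on $g$.
\begin{enumerate}
\item[(a)] There are $O(1+|I|e^{2a})$ cylinders with $a(C)\leq a$ and $s(C)\in I$.
\item[(b)] Let $u\in\R$ and $0<\epsilon<1/2$. Consider the cylinders with $a(C)\leq u-1$ and $e^{-a(C)-u}\leq|I|$. The set of $s\in I$ such that $|s-s(C)|\leq\epsilon e^{-a(C)-u}$ for one of them has measure $O(\epsilon|I|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
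If $a(C)\leq a$ and $|s-s(C)|\leq e^{-2a-2}$, then $\Mod_C(s,a+1)>1$. For each $s$ there are at most $N$ such cylinders, which gives (a). In (b) we have $\Mod_C(s,u)>1$ on the interval $|s-s(C)|\leq\frac12e^{-a(C)-u}$. These intervals overlap at most $N$ times, so those that meet $I$ have total length at most $3N|I|$.
\end{proof}

\begin{lemma}\label{lem:relay}
Suppose that $s$ is not the slope of a cylinder and $\sigma(s)>v>0$. Then there are distinct cylinders $C_j$ and times $t_j$ increasing to infinity such that $C_j$ and $C_{j+1}$ are disjoint, are not parallel, and both have modulus at least $e^{2vt_j}$ at $(s,t_j)$.
\end{lemma}

\begin{proof}
The compact intervals $\{t\geq1:\Mod_C(s,t)\geq e^{2vt}\}$ form a locally finite cover of a half line. Take a minimal subcover, list it in order, and choose $t_j$ in the intersection of the $j$th interval with the next. Parallel cylinders give nested intervals, so consecutive cylinders are not parallel. They are disjoint by (\ref{eq:cross}).
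\end{proof}

\section{Proof of Theorem~\ref{th:upper}}

The functions $f_H$ and $f_P$ are continuous, and we may rotate $X$. So it is enough to fix $0<v<1/3$ and bound the dimensions of the set of $s\in[-1,1]$ that have $\sigma(s)>v$ and are not slopes of cylinders. Put $\kappa=(1+v)/(1-v)$.

For such an $s$, write $m_C=-\frac12\log|s-s(C)|$. Let $\Pi_s$ be the union of the intervals $[a(C),m_C]$ over all cylinders with $a(C)\geq1$ and $m_C\geq a(C)/(1-v)$. This union is locally finite. Let $F_s(T)$ be the measure of $[0,T]\setminus\Pi_s$.

\begin{lemma}\label{lem:cover}
For an integer $T\geq2$, the set of $s$ with $F_s(T)\leq\beta T$ can be covered by $\exp(2\beta T+O(\log^2T))$ intervals of length $e^{-2T}$.
\end{lemma}

\begin{proof}
Cover $\Pi_s\cap[0,T]$ by a minimal family of the intervals $[a(C),m_C]$. No point lies in three of them, and the ratio of the endpoints of each is at least $1/(1-v)$. So there are $O(\log T)$ of them. Trim them to nonoverlapping intervals $[p_i,q_i]\subset[0,T]$ with integer endpoints. This loses length $O(\log T)$, and there are $\exp O(\log^2T)$ possible resulting patterns.

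Fix a pattern, and suppose that $s$ has been located within $e^{-2p_i}$. The cylinder responsible for $[p_i,q_i]$ has $a(C)\leq p_i$ and $|s-s(C)|\leq e^{-2q_i}$. By Lemma~\ref{lem:count}(a) there are $O(1)$ possibilities for it, and each locates $s$ within $e^{-2q_i}$. Across a gap of length $\ell$ in the pattern, we subdivide each interval into $O(e^{2\ell})$ pieces. Multiplying these factors gives the bound.
\end{proof}

Set $\phi=\liminf F_s(T)/T$ and $\psi=\limsup F_s(T)/T$. By Lemma~\ref{lem:cover}, the set where $\phi<\beta$ has Hausdorff dimension at most $\beta$. The set where $\psi<\beta$ is a countable union of sets of upper box dimension at most $\beta$, so it has packing dimension at most $\beta$. It remains to show that $\phi\leq f_H(v)$ and $\psi\leq f_P(v)$.

We may assume $\psi>0$. Then $\Pi_s$ has infinitely many components, and $\psi$ is the limit of $F_s(p')/p'$ along a sequence of their left endpoints $p'$. At time $t=(p'-1)/(1-v)$ some cylinder has modulus at least $e^{2vt}$. By (\ref{eq:mod}) it satisfies
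$$a(C)\leq p'-1,\qquad 2m_C-a(C)\geq\kappa(p'-1).$$
Since $s$ is not the slope of a cylinder, $a(C)\to\infty$ with $p'$. Hence $[a(C),m_C]$ lies in an earlier component $[p,q]$ of $\Pi_s$, and
$$2q-p\geq\kappa(p'-1).$$

Pass to a subsequence on which $F_s(q)/q\to u$ and $p/q\to\xi$. We have $\xi\leq2-\kappa<1$. Since $F_s(p)=F_s(q)$, we also have $\phi\leq u\leq\psi\xi$. The inequality $p'-F_s(p')\geq q-F_s(q)$ gives $(1-\psi)(2-\xi)\geq\kappa(1-u)$. Thus $\psi<1$ and
\begin{equation}\label{eq:opt}
(1-\psi)(2-u/\psi)\geq\kappa(1-u).
\end{equation}
Both sides are affine in $u$, and the inequality is false at $u=\psi$. So it remains true when $u$ is decreased. Taking $u=0$ gives $\psi\leq1-\kappa/2=f_P(v)$. Taking $u=\phi$ gives
$$\big(2-\kappa+(1+\kappa)\phi\big)\psi\geq2\psi^2+\phi\geq2\psi\sqrt{2\phi}.$$
With $w=\sqrt{2\phi}$ this says $w^2-2(1-v)w+1-3v\geq0$. Since $w<1$, it follows that $w\leq1-v-\sqrt{v+v^2}$, that is, $\phi\leq f_H(v)$. \qed

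\section{Finding and stretching cylinders}

The first lemma produces many cylinders, provided that some area is not occupied by cylinders of very large modulus.

\begin{lemma}\label{lem:branch}
There is $B=B(g)\geq2$ with the following property. Let $X$ have area at most $1$, and let $L\geq1$, $K\geq BL$ and $a\geq m+2K$. Suppose that the cylinders with $\Mod(s^*,m)\geq e^{2K}$ leave area at least $e^{-L}/2$ uncovered. Then there are at least $\exp(2(a-m)-BL)$ cylinders $E$ with
$$|E|\geq e^{-L-B},\qquad a-BL\leq a(E)\leq a,$$
whose slopes are $e^{-2a}$-separated and lie in the middle half of the interval $I=s^*+e^{-2m}[\frac12,1]$.
\end{lemma}

\begin{proof}
The implied constants below depend only on $g$, and $B$ is chosen last. Let $\mathcal D$ be the set of cylinders in the hypothesis; there are at most $N$. Put $A=e^{-L}/2$ and $\Lambda=2c^{-4}/A$. Moduli at $(s,m)$ and $(s^*,m)$ differ by a factor of at most $3$ when $s\in I$.

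For $s\in I$ and $D\in\mathcal D$, formula (\ref{eq:mod}) shows that the times $t\geq m$ with $c^3\leq\Mod_D(s,t)\leq\Lambda$ lie in an interval of length $O(L)$. The same is true if $D$ is horizontal. Fix $N+1$ times in $[a-O(L),\,a+2\log c]$, spaced further apart than this length. For each $s\in I$ there is one of these times, $t$, at which no $D\in\mathcal D$ has modulus in $[c^3,\Lambda]$.

On $g_th_sX$, compress the widths of those $D\in\mathcal D$ that have modulus greater than $\Lambda$, until their total area is less than $cA$. The new surface has area at least $A$. By the theorem of Vorobets it has a cylinder $E$ of area at least $cA$, modulus at least $c^3$ and width at least $c^2\sqrt A$. The compressed cylinders have circumference less than $c^2\sqrt A$, so $E$ does not cross them, and it is too large to be one of them. Hence $E$ is a cylinder of the original surface. By the choice of $t$, it is not in $\mathcal D$. In particular it is not horizontal, and
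\begin{equation}\label{eq:E}
a(E)\leq t-\tfrac32\log c\leq a,\qquad |s-s(E)|\leq c^{-3/2}e^{-a(E)-t}.
\end{equation}

Let $b$ be a large constant. Call $s$ exceptional if $a(E)\leq t-b$, and put $u=t-b+1$. We must have $e^{-a(E)-u}\leq|I|$. Otherwise (\ref{eq:mod}) and (\ref{eq:E}) would give $1/\Mod_E(s^*,m)=O(e^{-2(u-m)})$, which is less than $e^{-2K}$ because $u-m\geq2K-O(L)$; then $E$ would lie in $\mathcal D$. So Lemma~\ref{lem:count}(b) applies at each of the $N+1$ times. The exceptional set has measure $O(e^{-b}|I|)$, and we fix $b$ so that this is at most $|I|/6$.

Each nonexceptional $s$ in the middle third of $I$ is within $\exp(-2a+O(L))$ of the slope of a cylinder $E$ with $|E|\geq cA$ and $a-O(L)\leq a(E)\leq a$. A maximal $e^{-2a}$-separated set of these slopes has the required size.
\end{proof}

\begin{lemma}\label{lem:persist}
Let $G$ be a $2$-bi-Lipschitz homeomorphism of translation surfaces that matches their zeros. If $C$ is a cylinder of modulus at least $40$, then $G(C)$ is homotopic to a cylinder of area at least $|C|/8$.
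\end{lemma}

\begin{proof}
Let $C$ have circumference $\ell$ and width $w$, and let $p$ lie on its middle curve. The point $G(p)$ is the center of an immersed flat disk of radius $w/4$. The image of the middle curve has length at most $2\ell$, so it lifts to this disk. The lift has distinct endpoints because the curve is essential. The segment joining them projects to a closed geodesic at distance at least $w/4-2\ell\geq w/5$ from the zeros. This geodesic has length at least $\ell/2$.
\end{proof}

Now let $\N$ be an orbit closure. Let $\mu$ be its Lebesgue measure, which is finite on the set of surfaces of area at most $2$. Two cylinders are \emph{$\N$-parallel} if they remain parallel on all nearby surfaces in $\N$. On almost every surface, all parallel cylinders are $\N$-parallel. We use three known results.
\begin{enumerate}
\item[(W1)] Shearing and stretching all the cylinders in one direction by the same linear map, while leaving the rest of the surface unchanged, gives a surface in $\N$ \cite[Theorem 1.1]{Wr}.
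\item[(W2)] In rank one, a direction that contains a cylinder is filled by cylinders. In rank at least two, some surface in $\N$ has two parallel cylinders that are not $\N$-parallel \cite[Theorems 1.5 and 1.10]{Wr}.
\item[(MW)] The ratios of circumferences of $\N$-parallel cylinders are bounded by a constant $R=R(\N)$ \cite[Theorem 1.4]{MiW}.
\end{enumerate}

Let $\varsigma$ be the slope of a cylinder on $X\in\N$. Define $\Phi_\tau X$ by applying
$$(x,y)\mapsto\big(x+(e^\tau-1)(x-\varsigma y),\;y\big)$$
to every cylinder of slope $\varsigma$. This is a flow on pairs $(X,\varsigma)$. It stays in $\N$ by (W1) and commutes with $h_s$. We identify curves on $X$ and $\Phi_\tau X$ by the natural piecewise affine homeomorphism. The flow has the following properties.
\begin{enumerate}
\item[(S1)] If a closed geodesic of slope $s'$ spends a fraction $\varphi$ of its length in the stretched cylinders, then its vertical holonomy is unchanged, and the slope of its holonomy becomes $s'+(e^\tau-1)\varphi(s'-\varsigma)$.
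\item[(S2)] The homeomorphism $g_th_sX\to g_th_s\Phi_\tau X$ is $2$-bi-Lipschitz if $|\tau|\leq1/10$ and $|\tau||\varsigma-s|e^{2t}\leq1/10$.
\item[(S3)] $\Phi_\tau$ changes the product of $\mu$ with counting measure by a factor $e^{O(|\tau|)}$.
\end{enumerate}
The first two are direct computations. For the third, divide the space of pairs into countably many measurable pieces on which the core curves of slope $\varsigma$ are fixed. Period coordinates on a piece are pairs $(\mathbf x,\mathbf y)\in V\times V$, where $V$ is a real subspace of relative cohomology. Let $W$ be the intersection of $V$ with the span of the classes dual to these cores. Then
$$\Phi_\tau(\mathbf x,\mathbf y)=\big(\mathbf x+(e^\tau-1)\eta,\,\mathbf y\big),$$
where $\eta=\eta(\mathbf x,\mathbf y)$ is the sum of the dual classes weighted by the horizontal widths of the cylinders. By (W1), $\eta\in W$. For $\xi\in W$ we have $\eta(\mathbf x+\xi,\mathbf y)=\eta(\mathbf x,\mathbf y)+\xi$. So $\Phi_\tau$ preserves each coset of $W\times\{0\}$ and dilates it by $e^\tau$. Fubini's theorem gives (S3).

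\section{Proof of Theorem~\ref{th:equal}}

Suppose first that $\N$ has rank one. Then absolute periods vary only by the action of $GL^+(2,\R)$, so parallel cylinders are always $\N$-parallel. Let $C,C'$ be nonparallel cylinders with circumferences $\ell\leq\ell'$. By (W2) and (MW), $C'$ is crossed by a closed geodesic parallel to $C$ of length at most $R\ell$. Hence $\Mod_{C'}\leq R$. Lemma~\ref{lem:relay} now shows that only directions of cylinders have positive speed.

For the rest of this section $\N$ has rank at least two.

\subsection{Chains of cylinders}

Fix $0<v<1/3$ and $r>(1-v)/(1-3v)$, and let $T$ be large. Set $t_1=0$ and $t_n=r^{n-2}T$ for $n\geq2$. Set $a_0=-10$ and $m_0=0$, and for $n\geq1$ define
$$a_n=(1-v)t_n,\qquad 2m_n-a_n=(1+v)t_{n+1},\qquad K_n=(a_{n+1}-m_n)/3.$$
By the choice of $r$ there is $\delta=\delta(v,r)>0$ such that
\begin{equation}\label{eq:gaps}
m_n-a_n,\quad K_n,\quad m_n-(2m_{n-1}-a_{n-1})\quad\text{are all at least }\delta t_{n+1}.
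\end{equation}

Take the two cylinders given by (W2), and perturb the surface so that the cross product of their holonomies is small and nonzero. Their areas stay bounded below, and an element of $SL(2,\R)$ makes both of them very short, with slopes $0$ and $3/4$. We obtain an open set $\U\subset\N$ of surfaces of area less than $1$, each with two distinguished cylinders $C_0,C_1$, such that
$$a(C_0),\,a(C_1)\leq-10,\qquad |s(C_0)|\leq1,\qquad 0.6<s(C_1)-s(C_0)<0.9,$$
and such that the width of $C_1$ exceeds $R$ times the circumference of $C_0$. Remove from $\U$ the null set where some parallel cylinders are not $\N$-parallel.

Let $L_0=L_1$ be a large constant depending on $\U$, and let $L_{n+1}=L_n+B$ for $n\geq1$. We will use that $L_n$ is nondecreasing, independent of $T$, and bounded by a polynomial in $n$. Thus $nL_n/t_{n+1}\to0$, both as $n\to\infty$ and, uniformly in $n$, as $T\to\infty$. Implied constants do not depend on $n$ or $T$.

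A \emph{chain} of length $n$ on $X\in\U$ is a sequence of cylinders $C_0,\dots,C_n$, beginning with the distinguished pair, such that
$$|C_j|\geq e^{-L_j},\qquad a_j-2BL_j\leq a(C_j)\leq a_j,$$
and such that the intervals $I_j=s(C_j)+e^{-2m_j}[\frac12,1]$ satisfy $I_{j+1}\subset I_j$ and $s(C_{j+1})\in I_j$. By (\ref{eq:mod}), for $j\geq1$,
\begin{equation}\label{eq:deep}
\Mod_{C_j}(s,t)\geq\tfrac12e^{2vt}\quad\text{if }|s-s(C_j)|\leq e^{-2m_j}\text{ and }t_j\leq t\leq t_{j+1}.
\end{equation}
So the limit slope of an infinite chain has speed at least $v$.

The last cylinder $C_n$ of a chain is disjoint from every cylinder parallel to $C_{n-1}$. For $n=1$ this follows from (MW) and the choice of $\U$. For $n\geq2$, look at the surface at $(s(C_n),t_n)$. There, by (\ref{eq:deep}) and (MW), those cylinders have circumference $O(e^{-vt_n})$, while $C_n$ has width at least $e^{-L_n}$.

Call a chain of length $n\geq1$ \emph{bad} if the cylinders with $\Mod(s(C_n),m_n)\geq e^{2K_n}$ cover more than half of $C_{n-1}$. Put
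$$Q_n=\exp\Big(2\sum_{j=1}^{n-1}(a_{j+1}-m_j)\Big).$$

\begin{proposition}\label{prop:bad}
The integral over $\U$ of the number of bad chains of length $n$ is at most $Q_n\exp(-K_n+O(nL_n))$.
\end{proposition}

\begin{proof}
Consider surfaces in $\N$ marked with $n+1$ homotopy classes of curves. Let $\tilde\mu$ be the product of $\mu$ with counting measure. Let $\Omega_n$ be the set where the area is at most $2$ and the curves are cores of cylinders with
$$|s(C_0)|\leq2,\qquad a(C_j)\leq a_j+2,\qquad |s(C_{j+1})-s(C_j)|\leq4e^{-2m_j}.$$
Lemma~\ref{lem:count}(a), applied to $C_0,C_1,\dots$ in turn, gives
\begin{equation}\label{eq:Omega}
\tilde\mu(\Omega_n)\leq e^{O(n)}Q_n.
\end{equation}

Let $\Phi_\tau$ stretch the cylinders of slope $\varsigma=s(C_{n-1})$. For $|\tau|\leq1/10$ it takes chains into $\Omega_n$. Indeed, $C_n$ is untouched, and $C_{n-1}$ only has its area multiplied by $e^\tau$. For $j\leq n-2$, apply (S2) and Lemma~\ref{lem:persist} at $(s(C_n),m_j)$. They show that $C_j$ persists, with $a(C_j)$ increased by at most $2$. By (S1) its slope moves by at most $e^{-2m_j}$.

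For a marked surface $\omega$, let $Z(\omega)$ be the set of $\tau\in[-1/10,1/10]$ such that $\Phi_\tau\omega$ is a bad chain. We claim that
\begin{equation}\label{eq:Z}
|Z(\omega)|\leq\exp(-K_n+O(L_n)).
\end{equation}
This proves the proposition. For $Z(\omega)$ is empty off $\Omega_n$, and by (S3) and Fubini's theorem the measure of the set of bad chains is $O(\int|Z(\omega)|\,d\tilde\mu)$.

To prove the claim we may assume that $Z(\omega)$ is nonempty. Then $s(C_n)$ is constant along the flow line. We shear so that it is $0$, and then $\frac12e^{-2m_{n-1}}\leq|\varsigma|\leq e^{-2m_{n-1}}$. Write $m=m_n$ and $K=K_n$. For each $\tau\in Z(\omega)$ choose a \emph{witness}: a cylinder $D$ on $\Phi_\tau\omega$ with
$$\Mod_D(0,m)\geq e^{2K},\qquad |D\cap C_{n-1}|\geq e^{-L_n}/2N.$$
The first condition gives
$$a(D)\leq m-K,\qquad |s(D)|\leq e^{-a(D)-m-K},$$
once we know that $D$ is not horizontal. By (\ref{eq:gaps}) we have $\Mod_{C_{n-1}}(0,m)<1$, so $D\neq C_{n-1}$. Hence $\Mod_D(0,m_{n-1})<1$ by (\ref{eq:cross}). It follows that $D$ is not horizontal and that $a(D)\geq m_{n-1}-1$. In particular $|s(D)|\leq|\varsigma|/2$.

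For each homotopy class $\gamma$ that occurs as a witness, fix one parameter $\tau_\gamma$ at which it occurs, and let $D$ be the cylinder there. Put
$$\rho_\gamma=e^{-a(D)-m}/|\varsigma|<1.$$
We compare two intervals centered at $\tau_\gamma$.

First, whenever $\gamma$ is a witness, its horizontal holonomy is at most $e^{-K-m}$ in absolute value. In (S1) we have $\varphi\geq e^{-L_n}/2N$, and $y_D\geq\exp(a(D)-O(L_n))$. So all parameters at which $\gamma$ is a witness satisfy
\begin{equation}\label{eq:small}
|\tau-\tau_\gamma|\leq\rho_\gamma\exp(-K+O(L_n)).
\end{equation}

Second, let $|\tau-\tau_\gamma|\leq\rho_\gamma/100$. At time $t=(a(D)+m)/2$ the cylinder $D$ has modulus at least $e^K/2$, and (S2) applies. By Lemma~\ref{lem:persist}, $\gamma$ is the core of a cylinder $D'$ on $\Phi_\tau\omega$ with $a(D')\leq a(D)+2$. By (S1), $|s(D')|\leq\frac1{20}e^{-a(D)-m}$. Hence $\Mod_{D'}(0,m)>1$.

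At a given $\tau$ this can happen for at most $N$ classes. Therefore $\sum_\gamma\rho_\gamma=O(1)$, and summing (\ref{eq:small}) gives (\ref{eq:Z}).
\end{proof}

\subsection{The Cantor set}

Suppose that a chain of length $n$ is not bad. Then Lemma~\ref{lem:branch} applies with $s^*=s(C_n)$, $m=m_n$, $a=a_{n+1}$, $K=K_n$ and $L=L_n$. It provides
$$k_n=\big\lceil\exp(2(a_{n+1}-m_n)-BL_n)\big\rceil$$
extensions to chains of length $n+1$, with $e^{-2a_{n+1}}$-separated slopes.

Start from $(C_0,C_1)$ with mass $1$. At each step discard the bad chains, and divide the mass of every other chain equally among its $k_n$ extensions. Each chain of length $n$ in this tree has mass
\begin{equation}\label{eq:mass}
w_n\leq e^{O(nL_n)}/Q_n.
\end{equation}
The mass lost is at most the sum over $n$ of $w_n$ times the number of bad chains of length $n$. By Proposition~\ref{prop:bad}, the integral of this sum over $\U$ is at most $\sum_n\exp(-K_n+O(nL_n))$. For large $T$ this is less than $\mu(\U)/4$. So for $X$ in a set of positive measure, at least half of the mass survives forever. The surviving mass defines a nonzero measure $\nu$ on the set of limit slopes, and that set lies in $D(v)$.

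Let $F(t)$ be the measure of $[0,t]\setminus\bigcup_{n\geq1}[a_n,m_n]$, and let $J$ be an interval of length $e^{-2t}$. If $a_n\leq t\leq m_n$, then $J$ meets $O(1)$ of the intervals $I_n$ in the tree. If $m_n\leq t\leq a_{n+1}$, it meets $O(e^{2(a_{n+1}-t)})$ of the intervals $I_{n+1}$. In both cases (\ref{eq:mass}) gives
$$\nu(J)\leq\exp(-2F(t)+o(t)).$$
So the lower and upper local dimensions of $\nu$ are everywhere at least $\liminf F(t)/t$ and $\limsup F(t)/t$ respectively. These limits are attained along the times $m_n$ and $a_n$. Summing a geometric series, we find that every set of positive $\nu$ measure has
\begin{align*}
\dim_H&\geq\frac{(1-3v)r-(1-v)}{(r-1)\big((1+v)r+1-v\big)},\\
\dim_P&\geq\frac{(1-3v)r-(1-v)}{2(1-v)(r-1)}.
\end{align*}
The second expression tends to $f_P(v)$ as $r\to\infty$. The first equals $f_H(v)$ at
$$r=1+\frac{2\sqrt{v/(1+v)}}{1-v-\sqrt{v+v^2}}.$$

The group $GL^+(2,\R)$ acts smoothly on directions and moves each ray a bounded distance. So the dimensions of $D(v)$ are constant on orbits, and by ergodicity the lower bounds hold almost everywhere. Countably many pairs $(v,r)$ suffice to treat all $v$, since $D(v)$ decreases with $v$ and $f_H,f_P$ are continuous. Together with Theorem~\ref{th:upper}, this proves Theorem~\ref{th:equal}. \qed

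\section{Proof of Theorem~\ref{th:two}}

\subsection{The stratum $\HH(2)$}

Let $C,C'$ be disjoint nonparallel cylinders on a surface in $\HH(2)$. Then the rest of the surface is a parallelogram spanned by their holonomy vectors.

To see this, triangulate the rest by saddle connections. Each of the four boundary circles of $C$ and $C'$ supplies a side of a triangle, since otherwise one of the cylinders would close up into a torus. So there are at least two triangles. Each triangle uses an angle $\pi$ at the zero, and so does each saddle connection on each boundary circle. The total angle is $6\pi$. Hence each circle is a single saddle connection, and there are exactly two triangles, glued along their remaining sides.

Let the surface have area $1$, and let $C_j$ be cylinders such that consecutive ones are disjoint and not parallel. Write $A_j=|C_j|$, and let $e_j$ be the area of the parallelogram left by $C_j$ and $C_{j+1}$. Then $A_j+A_{j+1}+e_j=1$, and
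\begin{equation}\label{eq:areas}
A_{j+2}-A_j=e_j-e_{j+1},\qquad |C_j\triangle C_{j+2}|\leq e_j+e_{j+1}.
\end{equation}
The following is a case of the criterion of Masur and Smillie \cite{MS}.

\begin{lemma}\label{lem:NE}
If $x_{C_j}-sy_{C_j}\to0$ and $\sum(e_j+e_{j+1})/A_j<\infty$, then the flow of slope $s$ is not ergodic.
\end{lemma}

\begin{proof}
By (\ref{eq:areas}), both $A_{2j}$ and $A_{2j+1}$ have positive limits. The sets $C_{2j}$ therefore converge in measure to a set of area strictly between $0$ and $1$. The flux of the vector field $(s,1)$ across each side of $C_j$ is $|x_{C_j}-sy_{C_j}|$. This tends to $0$, so the limit set is invariant.
\end{proof}

For an infinite chain of Section~5 with limit slope $s$, we have
\begin{equation}\label{eq:hol}
y_{C_j}\leq e^{(1-v)t_j},\qquad |x_{C_j}-sy_{C_j}|\leq e^{-(1+v)t_{j+1}},\qquad e_j\leq e^{-2vt_{j+1}},
\end{equation}
where $e_j$ is the absolute value of the cross product of the holonomies of $C_j$ and $C_{j+1}$. Also $|C_j|\geq e^{-L_j}$. So after rescaling the area, Lemma~\ref{lem:NE} applies. All but countably many directions are minimal, and (b) follows as in Section~5.

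To prove (c), let $\sigma(s)>v>3-2\sqrt2$. Then $\kappa=(1+v)/(1-v)>\sqrt2$. The direction of a cylinder is nonergodic, so we may take $C_j$ and $t_j$ from Lemma~\ref{lem:relay}. Computing at $(s,t_j)$ gives
$$|x_{C_j}-sy_{C_j}|\leq e^{-t_j},\qquad e_j\leq\sqrt{A_jA_{j+1}}\,e^{-2vt_j}.$$
By (\ref{eq:areas}), $A_j\leq A_{j+2}+e_{j+1}\leq2\sqrt{A_{j+2}}$. Therefore
$$\log(1/A_j)=O(2^{j/2}).$$
A parallelogram contains no cylinder, so $C_j$ and $C_{j+2}$ meet. By (\ref{eq:cross}), the time intervals on which they have modulus greater than $1$ are disjoint. The first contains $t_j$ and $(1+v)t_j-1$. The second contains $(1-v)t_{j+1}+1$ and $t_{j+1}$. Hence $t_{j+1}\geq\kappa t_j-O(1)$, and $t_j$ grows at least like $\kappa^j$. Since $\kappa>\sqrt2$, the series in Lemma~\ref{lem:NE} converges. This proves (c).

\subsection{The stratum $\HH(1,1)$}

We need three facts about this stratum.

First, suppose that every saddle connection parallel to a cylinder $C$ has relative homology class proportional to the core of $C$. This holds for all cylinders on almost every surface. Such saddle connections are simple closed curves with primitive classes, so each side of $C$ is a single loop. The two loops lie at different zeros. Otherwise the two sectors of $C$ at their common zero would be separated by two angles that are multiples of $2\pi$ and add up to $2\pi$. One of these angles would vanish, and $C$ would close up into a torus.

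Second, let $C,C'$ be two such cylinders that are disjoint and not parallel. Let $e$ be the absolute value of the cross product of their holonomies. The rest of the surface has one boundary component at each zero, made of two sides and two corners of total angle $2\pi$. By the Gauss--Bonnet formula it is a flat annulus. It develops onto the region between two periodic zigzag lines. Its area is $e$ plus the signed area, over one period, between the two lines through the reflex vertices. So if its area exceeds $e$, it consists of two triangles of area $e/2$ and a \emph{third cylinder}, whose core is homologous to $[C']\pm[C]$.

Third, we use the real Rel flow. It adds $u$ to the horizontal holonomy of every path from the first zero to the second, and it fixes absolute periods and area. It is defined for all $u$ on almost every surface and preserves $\mu$; see \cite{MiWe}. A cylinder $C$ persists under this flow as long as its area is positive. The area is determined by the zeros nearest to its two sides, so it is locally a minimum of affine functions of $u$, and hence concave. By the first fact, on almost every orbit its derivative is $\pm y_C$ for all but countably many $u$.

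\medskip
We now modify the tree of Section~5. Call $n$ \emph{special} if $n=2^{2^k}$ or $n=2^{2^k}+1$ with $k\geq k_0$. For special $n$ put $L_{n+1}=n^2L_n$ instead of $L_n+B$. The sequence $L_n$ still grows at most polynomially.

At a special step, apply Lemma~\ref{lem:branch} with $a'=a_{n+1}-L_{n+1}$ in place of $a_{n+1}$. Divide the mass equally among $\lceil\exp(2(a'-m_n)-BL_n)\rceil$ of the resulting cylinders $E$. The estimate (\ref{eq:mass}) still holds. Each $E$ is disjoint from $C_n$, because both have large modulus at $(s(E),t_{n+1})$. Discard $E$ if
\begin{equation}\label{eq:waste}
\operatorname{area}(X)-|C_n|-|E|\leq2e^{-L_{n+1}}.
\end{equation}

We estimate the loss as in Proposition~\ref{prop:bad}, using Rel in place of $\Phi_\tau$. Let $\rho=e^{-L_n-B-a'}/10$. For $|u|\leq2\rho$, the area of each of $C_0,\dots,C_n,E$ changes by at most a fifth, and the slopes do not change. So the marked surface stays in the set defined like $\Omega_{n+1}$ with $a'$ in place of $a_{n+1}$. That set has measure at most $e^{O(n)}Q_ne^{2(a'-m_n)}$.

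We have $y_E\geq\exp(a'-O(L_n))\geq2y_{C_n}$. So the range of $u$ splits into at most two intervals, on each of which the left side of (\ref{eq:waste}) is monotone and changes at rate at least $y_E/2$. Hence (\ref{eq:waste}) holds for a proportion at most $\exp(-L_{n+1}+O(L_n))$ of the parameters $|u|\leq\rho$. By Fubini's theorem and (\ref{eq:mass}), the integral over $\U$ of the mass discarded at step $n$ is at most
$$\exp\big(-n^2L_n+O(nL_n)\big).$$
The implied constant is independent of $k_0$. We choose $k_0$, before $T$, so that the sum of these terms over special $n$ is less than $\mu(\U)/8$.

If $E$ is not discarded, then by (\ref{eq:hol}) the pair $C_n,E$ has a third cylinder $E'$, of area at least $e^{-L_{n+1}}$. Its holonomy is that of $E$ plus or minus that of $C_n$. Therefore
\begin{gather*}
a(E')\leq a'+1+L_{n+1}/2\leq a_{n+1},\\
|s(E')-s(E)|\leq2e^{-2m_n}y_{C_n}/y_E=o(e^{-2a_{n+1}}).
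\end{gather*}
Let $C_{n+1}$ be whichever of $E,E'$ has smaller area. The result is again a chain, and the new slopes are still $e^{-2a_{n+1}}$-separated. Thus the dimension estimates of Section~5 are unchanged. Part (a) now follows from the next proposition.

\begin{proposition}
If the limit slope of an infinite chain in the modified tree is not the slope of a saddle connection, then its flow is uniquely ergodic.
\end{proposition}

\begin{proof}
Shear and rescale so that the direction is vertical and the area is $1$. This changes (\ref{eq:hol}) only by constant factors. The flow is minimal. By a theorem of Katok \cite{Ka}, an invariant probability measure of a minimal flow is determined by its asymptotic cycle in $H_1(X;\R)$. We show that every ergodic measure has the same cycle $\lambda$ as area.

Write $A_j=|C_j|$. For a cylinder $C$ let $z(C)=[C]/y_C\in H_1(X;\R)$, and put $z_j=z(C_j)$. These classes are bounded. To assign homology classes to arcs, fix smooth closed $1$-forms that vanish near the zeros and represent a basis of cohomology.

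A vertical segment crossing $C$ has length $\ell=|C|/|x_C|$ and spirals around the core. Its class is
\begin{equation}\label{eq:spiral}
\ell\,z(C)+O\big(1+y_C+\ell\,s(C)^2\big).
\end{equation}
Let $\eta_j=e^{-\delta't_{j+1}}$, where $\delta'>0$ is small. If $C_j$ and $C_{j+1}$ have a third cylinder, then its class $z$ is $z_{j+1}+O(y_{C_j}/y_{C_{j+1}})=z_{j+1}+O(\eta_j)$. The part of the surface outside these two or three cylinders has area at most $e_j$. Integrating (\ref{eq:spiral}) over all crossings and using (\ref{eq:hol}), we get
\begin{equation}\label{eq:lambda}
\lambda=A_jz_j+(1-A_j)z_{j+1}+O(\eta_j).
\end{equation}

Put $\Delta_j=z_{j+1}-z_j$. Comparing (\ref{eq:lambda}) for $j$ and $j+1$ gives
$$(1-A_{j+1})\Delta_{j+1}=-A_j\Delta_j+O(\eta_j).$$
Since $1-A_{j+1}\geq A_j\geq e^{-L_j}$, we obtain
$$\|\Delta_{j+1}\|\leq\frac{A_j}{1-A_{j+1}}\|\Delta_j\|+O(e^{L_j}\eta_j).$$
The errors are summable, and the factor $A_j/(1-A_{j+1})$ is at most $1$. If $j-1$ and $j$ are both special, then $A_j\leq1/2$ and $A_{j+1}\leq(1-A_j)/2$, so the factor is at most $2/3$. This happens infinitely often. Hence $\Delta_j\to0$, and $z_j\to\lambda$ by (\ref{eq:lambda}).

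Finally, let $j$ be special. The surface then consists of two triangles and three cylinders, each cylinder having area at least $e^{-L_{j+1}}$. An infinite vertical leaf crosses triangles and cylinders alternately. By (\ref{eq:hol}), a crossing of a triangle has length $O(e^{(1-v)t_{j+1}})$, while a crossing of a cylinder has length at least a constant times $e^{(1+v)t_{j+1}-L_{j+1}}$. By (\ref{eq:spiral}) and the ergodic theorem, the asymptotic cycle of every ergodic measure lies within $O(\eta_j)$ of the segment from $z_j$ to $z_{j+1}$. Letting $j\to\infty$ shows that it equals $\lambda$.
\end{proof}

\begin{thebibliography}{MiWe}

\bibitem[Al]{Al} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh and C. Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. 23 (2021).

\bibitem[AM]{AM} P. Apisa and H. Masur, \emph{Divergent on average directions of Teichm\"uller geodesic flow}, J. Eur. Math. Soc. 24 (2022).

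\bibitem[AC]{AC} J. Athreya and J. Chaika, \emph{The Hausdorff dimension of non-uniquely ergodic directions in $\HH(2)$ is almost everywhere $1/2$}, Geom. Topol. 19 (2015).

\bibitem[BCC]{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, \emph{Hausdorff dimension and uniform exponents in dimension two}, Math. Proc. Cambridge Philos. Soc. 167 (2019).

\bibitem[BL]{BL} Y. Bugeaud and L. Liao, \emph{Uniform Diophantine approximation related to $b$-ary and $\beta$-expansions}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem[Cha]{Cha} J. Chaika, \emph{Homogeneous approximation for flows on translation surfaces}, arXiv:1110.6167.

\bibitem[ChM]{ChM} J. Chaika and H. Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020).

\bibitem[Che]{Che} Y. Cheung, \emph{Hausdorff dimension of the set of nonergodic directions}, Ann. of Math. 158 (2003).

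\bibitem[CE]{CE} Y. Cheung and A. Eskin, \emph{Unique ergodicity of translation flows}, Fields Inst. Commun. 51 (2007).

\bibitem[CM]{CM} Y. Cheung and H. Masur, \emph{A divergent Teichm\"uller geodesic with uniquely ergodic vertical foliation}, Israel J. Math. 152 (2006).

\bibitem[CRS]{CRS} Y.-E. Choi, K. Rafi and C. Series, \emph{Lines of minima and Teichm\"uller geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem[DFSU]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

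\bibitem[GF]{GF} I. Gottlieb Fenves, \emph{The Hausdorff dimension of nonergodic directions is $1/2$ on almost every translation surface}, arXiv:2612.25047.

\bibitem[Ka]{Ka} A. Katok, \emph{Invariant measures of flows on orientable surfaces}, Dokl. Akad. Nauk SSSR 211 (1973).

\bibitem[MTW]{MTW} L. Marchese, R. Trevi\~no and S. Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, Comment. Math. Helv. 93 (2018).

\bibitem[Ma]{Ma} H. Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992).

\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem[Mi1]{Mi1} Y. Minsky, \emph{Harmonic maps, length, and energy in Teichm\"uller space}, J. Differential Geom. 35 (1992).

\bibitem[Mi2]{Mi2} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

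\bibitem[MiWe]{MiWe} Y. Minsky and B. Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[MiW]{MiW} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017).

\bibitem[Tr]{Tr} R. Trevi\~no, \emph{On the ergodicity of flat surfaces of finite area}, Geom. Funct. Anal. 24 (2014).

\bibitem[Vo]{Vo} Ya. Vorobets, \emph{Periodic geodesics on translation surfaces}, arXiv:math/0307249.

\bibitem[Wr]{Wr} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
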